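\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{exam}[theo]{Example}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gb}{\overline{G}}

\begin{document}
\title{Cocycle Conjugacy of Tempered Bogoliubov Actions of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a free group, a surface group, or any icc hyperbolic group of conformal dimension less than $2$ has only one tempered Bogoliubov action on the AFD factor of type $\mathrm{II}_1$, up to cocycle conjugacy. This comes from a Weyl--von Neumann theorem for all icc hyperbolic groups: any two tempered representations are equivalent modulo the Schatten $p$-class when $p\geq 2$ exceeds the conformal dimension of the boundary.
\end{abstract}

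\maketitle

\section{Introduction}
The classification of group actions on the approximately finite dimensional (AFD) factor of type $\mathrm{II}_1$ is built on uniqueness theorems. By Connes \cite{C}, Jones \cite{J} and Ocneanu \cite{O}, a discrete amenable group has a single outer action up to cocycle conjugacy. Masuda--Tomatsu \cite{MT} and Shimada \cite{Sh} obtained uniqueness for Rohlin actions of $\mathbf{R}$ and of locally compact abelian groups, and Houdayer--Marrakchi \cite{HM} have recently shown that every outer flow with full Connes spectrum has the Rohlin property. All these proofs depend on amenability. For non-amenable groups uniqueness fails \cite{J2}, \cite{BV}, and Popa \cite{P} found strong rigidity for Bernoulli and Bogoliubov shifts of groups with property (T). It is then natural to ask whether a large natural family of actions of a non-amenable group can still form one cocycle conjugacy class. The closest result known to us is due to Vaes--Verraedt \cite{VV}. They identify Bernoulli crossed products of free products by co-inducing Ocneanu's theorem from an amenable free factor, following Bowen's work on orbit equivalence \cite{Bo} (see also \cite{Bo2}). In this paper we prove a uniqueness theorem which needs neither a Bernoulli structure nor a free product decomposition. For free groups, surface groups and all other icc hyperbolic groups of conformal dimension less than $2$, the Bogoliubov actions of \emph{all} nonzero tempered representations are cocycle conjugate. Among representations of infinite multiplicity, this class of actions characterizes temperedness (Theorem \ref{main}).

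In place of a Rohlin type theorem we use a perturbation theorem, which holds for every icc hyperbolic group (Theorem \ref{wvn}). Since such a group is $\mathrm{C}^*$-simple, Voiculescu's theorem \cite{V} shows that any two of its tempered representations are equivalent modulo compact operators. We replace the compact operators by the Schatten $p$-class, for any $p\geq 2$ larger than the conformal dimension. Voiculescu's version of his theorem for normed ideals \cite{V2} does not apply here. It requires an approximate unit which is quasicentral in the $p$-norm, and the regular representation of a non-amenable group has none for $p<\infty$. Particular representations of free groups are known to be finite rank perturbations of the regular one \cite{PSz}, and Emerson--Nica \cite{EN} used the boundary to construct finitely summable Fredholm modules for hyperbolic groups. To our knowledge, the statement for arbitrary tempered representations is new even for $\mathbf{F}_2$.

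Section \ref{pre} collects what we need on Schatten classes, hyperbolic groups and Clifford algebras. In Section \ref{classification} we state and prove the two theorems. The central step is a damping technique, which turns certain unbounded approximate intertwiners into bounded ones at an arbitrarily small cost in the $p$-norm. Section \ref{ex} contains examples and indicates the limits of the results.

\section{Preliminary}
\label{pre}

\subsection{Notations}
Hilbert spaces are separable, and are either all real or all complex. A representation $\pi$ on $H_\pi$ is accordingly orthogonal or unitary, and $\pi^\infty$ is its infinite multiple. Let $G$ be a group with a finite symmetric generating set $S$ and word length $|\cdot|$. On $\ell^2(G)$, set
\[ \rho(g)\delta_x:=\delta_{xg^{-1}},\qquad \lambda(g)\delta_x:=\delta_{gx},\qquad M_f\delta_x:=f(x)\delta_x . \]
We always regard $\ell^2(G)$ as the space of the regular representation $\rho$. A representation is \textit{tempered} if it (in the real case, its complexification) is weakly contained in the regular representation.

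Fix $2\leq p<\infty$, and let $\mathcal{S}_p$ be the Schatten class with norm $\|\cdot\|_p$. For $T\colon H_\pi\to H_\sigma$ and $s\in S$, set
\[ \partial_sT:=\sigma(s)T-T\pi(s),\qquad [T]:=\max_{s\in S}\|\partial_sT\|_p\in[0,\infty]. \]
We call $[T]$ the \textit{defect} of $T$. Each $\partial_s$ satisfies the Leibniz rule, and $[T^*]=[T]$. Note that $[\lambda(g)]=0$ and
\[ \partial_sM_f=M_{\nabla_sf}\,\rho(s),\qquad \text{where } \nabla_sf(x):=f(xs)-f(x). \]
We use the following facts.

(S1) If $A\in\mathcal{S}_p$ and a bounded sequence $T_n$ tends to $0$ strongly, then $\|T_nA\|_p\to0$ and $\|AT_n^*\|_p\to0$. The $p$-norm is lower semicontinuous for the strong topology.

(S2) As $p\geq2$, we have $\sum_i\|Ae_i\|^p\leq\|A\|_p^p$ for an orthonormal basis $\{e_i\}$. The $p$-norm of a row $(A_1,A_2,\dots)$ is at most $(\sum_i\|A_i\|_p^2)^{1/2}$.

(S3) A bounded sequence in $\mathcal{S}_p$ (or in $\mathcal{S}_p^{\,S}$) whose matrix entries tend to $0$ is weakly null. By Mazur's lemma, each of its tails has convex combinations of arbitrarily small norm.

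(S4) Potapov--Sukochev \cite{PS} proved that $\|f(A)-f(B)\|_p\leq c_p\mathrm{Lip}(f)\|A-B\|_p$ for self-adjoint $A,B$ and Lipschitz $f\colon\mathbf{R}\to\mathbf{R}$. Hence $[f(A)]\leq c_p\mathrm{Lip}(f)[A]$.

\subsection{Hyperbolic Groups}
From now on, $G$ is a non-elementary hyperbolic group with no nontrivial finite normal subgroup, or equivalently an infinite icc hyperbolic group. For the standard facts below, see \cite{BH} and \cite{KB}. Let $\Gb=G\cup\partial G$ be the Gromov compactification and $(\cdot|\cdot)$ the Gromov product based at $e$. Fix $\delta>0$ such that
\begin{equation}\label{hyp}
(y|\zeta)\geq\min\{(y|z),(z|\zeta)\}-\delta,\qquad \bigl|(x|y)+(x^{-1}|x^{-1}y)-|x|\bigr|\leq\delta
\end{equation}
for $x\in G$ and $y,z,\zeta\in\Gb$, and such that $(x|\zeta)\geq|x|-\delta$ when $x$ lies on a geodesic ray from $e$ to $\zeta$. The left side of the second inequality is $0$ if $y\in G$. The first inequality gives, for every $D$,
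\begin{equation}\label{count}
\sup_{y\in\Gb,\ m\geq0}\#\{x\in G : |x|=m,\ (x|y)\geq m-D\}<\infty .
\end{equation}
If $z_n\to\xi\in\partial G$ and $z_n^{-1}\to\eta$, then the maps $z_n$ converge to $\xi$ uniformly on compact subsets of $\Gb\setminus\{\eta\}$. The group acts faithfully on $\partial G$ and properly on the space of distinct triples. Every nonempty open subset of $\partial G$ contains both fixed points of some element of infinite order.

The (Ahlfors regular) \textit{conformal dimension} $Q(G)$ is the infimum of the numbers $Q$ such that $\partial G$ has an Ahlfors $Q$-regular metric quasisymmetric to a visual metric. It is always finite. Let $\mathcal{A}$ be the set of real functions $f\in C(\Gb)$ for which $\sum_{|x|=m}|\nabla_sf(x)|^p$ decays exponentially in $m$ for each $s\in S$. The next lemma is a quantitative form of a result of Bourdon--Pajot \cite{BP} (see also \cite{BK}).

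\begin{lemm}\label{ury}
Suppose that $p>Q(G)$. For disjoint closed sets $K,Y\subset\Gb$, there is $f\in\mathcal{A}$ with $0\leq f\leq1$, $f=0$ near $K$ and $f=1$ near $Y$.
\end{lemm}
\begin{proof}
The set $\mathcal{A}$ is a unital algebra which contains the finitely supported functions and is stable under composition with Lipschitz functions. By the Stone--Weierstrass theorem, it suffices to show that it separates the points of $\partial G$.

Let $d_0\asymp e^{-a(\cdot|\cdot)}$ be a visual metric, and let $d$ be a $Q$-regular metric quasisymmetric to it with $Q<p$. Choose points $\xi_x\in\partial G$ such that $|x|-(x|\xi_x)$ is bounded on $G$. Extend a $d$-Lipschitz function $f$ on $\partial G$ to $\Gb$ by $f(x):=f(\xi_x)$. This extension is continuous. Set
\[ r(x):=\inf\{d(\xi_x,\zeta) : d_0(\xi_x,\zeta)\geq\tfrac12\operatorname{diam}(d_0)\,e^{-a|x|}\}. \]
Since $d_0(\xi_x,\xi_{xs})\leq Ce^{-a|x|}$, quasisymmetry gives $|\nabla_sf(x)|\leq C'r(x)$. By \eqref{count}, the open $d$-balls $B(\xi_x,r(x))$ with $|x|=m$ have overlap bounded independently of $m$. Hence $\sup_m\sum_{|x|=m}r(x)^Q<\infty$. Finally, $\partial G$ is uniformly perfect, so the identity map from $d_0$ to $d$ is H\"older (Chapter 11 of \cite{He}), and $r(x)$ decays exponentially in $|x|$. As $p>Q$, we get $f\in\mathcal{A}$.
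\end{proof}

Let $Z_n$ be the simple random walk on $(G,S)$ starting at $e$. It converges almost surely to a point $Z_\infty\in\partial G$, whose law $\nu$ is non-atomic and has full support \cite{K}.

\begin{lemm}\label{walk}
\textup{(1)} The stabilizer of $Z_\infty$ is almost surely trivial.

\textup{(2)} There is a constant $\kappa$ with the following property. Let $T\colon\ell^2(G)\to H_\pi$ have finite defect, and set $v(x):=\pi(x)T\delta_x$. Then $\|\nabla_sv(x)\|\to0$ as $|x|\to\infty$, the sequence $v(Z_n)$ converges almost surely, and $\mathbf{E}\|\lim_n v(Z_n)-v(e)\|\leq\kappa[T]$.
\end{lemm}
\begin{proof}
(1) Suppose that $\nu(\mathrm{Fix}\,k)>0$. By martingale convergence, we have $\nu(Z_n^{-1}\mathrm{Fix}\,k)\to1$ almost surely on the event $Z_\infty\in\mathrm{Fix}\,k$. So there are conjugates $k_n$ of $k$ with $\nu(\mathrm{Fix}\,k_n)\to1$. Take three disjoint compact sets of positive measure. For large $n$, the element $k_n$ fixes a point in each of them. By properness on triples, the $k_n$ lie in a finite set. Thus one of them fixes almost every point, hence every point, and $k=e$.

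(2) We have $(\partial_sT)\delta_x=\pi(sx^{-1})(v(x)-v(xs^{-1}))$. So $\sum_x\|\nabla_sv(x)\|^p\leq[T]^p$ by (S2). By Kesten's theorem, there is $r<1$ with $\mathbf{P}(Z_n=x)\leq r^n$ for all $n$ and $x$. Hence $\mathbf{E}\|v(Z_{n+1})-v(Z_n)\|\leq r^{n/p}[T]$, and we sum over $n$.
\end{proof}

A \textit{boundary representation} is a representation $\sigma$ with a projection valued measure $P$ on $\partial G$ such that $\sigma(g)P(B)\sigma(g)^{-1}=P(gB)$. Every tempered representation is contained in a boundary representation. Indeed, a representation of $\mathrm{C}^*_r(G)$ extends, on a larger space, to a representation of $C(\partial G)\rtimes_rG$. In the real case, we complexify first and then forget the complex structure. For free groups, such realizations are studied in \cite{HKS}.

\subsection{Bogoliubov Actions}
Let $H$ be an infinite dimensional real Hilbert space. The Clifford algebra of $H$ is generated by self-adjoint elements $c(w)$, linear in $w\in H$, with $c(w)^2=\|w\|^2$. Its weak closure $R(H)$ with respect to the trace $\tau$ is the AFD factor of type $\mathrm{II}_1$. We write $\|y\|_\tau:=\tau(y^*y)^{1/2}$. An orthogonal operator $U\colon H\to H'$ induces an isomorphism $\alpha_U\colon R(H)\to R(H')$ with $\alpha_U(c(w))=c(Uw)$.

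\begin{defi}
The Bogoliubov action of an orthogonal representation $\pi$ is the action $\alpha^\pi_g:=\alpha_{\pi(g)}$ of $G$ on $R(H_\pi)$. We call it tempered if $\pi$ is nonzero and tempered.
\end{defi}

Nonzero tempered representations of $G$ are infinite dimensional, because $G$ is not amenable. The action $\alpha^\rho$ is the fermionic Bernoulli shift. We call an element of $R(H)$ \textit{real} if it lies in the weak closure of the real algebra generated by $c(H)$. Real elements have real trace and are preserved by Bogoliubov automorphisms. The following is a quantitative form of a part of Blattner's theorem \cite{Bl}.

\begin{lemm}\label{spin}
If $T$ is an orthogonal operator on $H$ with $\|T-1\|_2<2$, then $\alpha_T=\Ad u$ for a real unitary $u$ with $\|u-1\|_\tau\leq\frac12\|T-1\|_2$.
\end{lemm}
\begin{proof}
Since $T-1$ is compact and $-1$ is not an eigenvalue of $T$, the space $\ker(T-1)^\perp$ is an orthogonal sum of planes. Each has an orthonormal basis $e_j,f_j$ in which $T$ is the rotation by an angle $2t_j$ with $\cos t_j>0$. We have $\|T-1\|_2^2=8\sum_j\sin^2t_j$. The commuting unitaries $u_j:=\cos t_j+(\sin t_j)\,c(f_j)c(e_j)$ implement these rotations. For a finite set $I$ of indices,
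\[ \Bigl\|\prod_{j\in I}u_j-1\Bigr\|_\tau^2=2-2\prod_{j\in I}\cos t_j\leq2\sum_{j\in I}\sin^2t_j . \]
So $u:=\prod_ju_j$ converges and has the required properties.
\end{proof}

\section{A Classification Theorem}
\label{classification}
Actions $\alpha$ on $M$ and $\beta$ on $N$ are \textit{outer conjugate} if there are an isomorphism $\theta\colon M\to N$ and unitaries $u_g\in M$ with $\Ad u_g\circ\alpha_g=\theta^{-1}\circ\beta_g\circ\theta$. They are \textit{cocycle conjugate} if, in addition, we can arrange that $u_{gh}=u_g\alpha_g(u_h)$. Here is the main theorem.

\begin{theo}\label{main}
Let $G$ be a non-elementary hyperbolic group with no nontrivial finite normal subgroup. Suppose that $Q(G)<2$.

\textup{(1)} Any two tempered Bogoliubov actions of $G$ are cocycle conjugate. The isomorphism can be chosen of the form $\alpha_U$, and the cocycle can be chosen so that $\max_{s\in S}\|u_s-1\|_\tau$ is arbitrarily small.

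\textup{(2)} Let $\pi$ be any nonzero orthogonal representation. Then $\alpha^{\pi^\infty}$ is cocycle conjugate to $\alpha^\rho$ if and only if it is outer conjugate to $\alpha^\rho$, if and only if $\pi$ is tempered.
\end{theo}

We will deduce (1) from the case $p=2$ of the following theorem, which holds for both real and complex scalars.

\begin{theo}\label{wvn}
Let $G$ be a non-elementary hyperbolic group with no nontrivial finite normal subgroup. Let $2\leq p<\infty$ and $p>Q(G)$. For any nonzero tempered representations $\pi,\sigma$ and any $\epsilon>0$, there is a unitary (in the real case, orthogonal) operator $U\colon H_\pi\to H_\sigma$ such that
\[ \|U\pi(s)U^*-\sigma(s)\|_p<\epsilon\qquad\text{for all } s\in S. \]
In particular, $U\pi(g)U^*-\sigma(g)\in\mathcal{S}_p$ for all $g\in G$.
\end{theo}

We assume that $p>Q(G)$ in the rest of this section. The plan is to embed $\pi$ into $\rho^\infty$, and $\rho^\infty$ into $\pi$, by isometries of small defect. Both embeddings are built from the operators of Proposition \ref{key}.

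\subsection{Cut-off Functions}
We first show that translates of finitely many functions give cut-offs at every scale.

\begin{lemm}\label{scale}
There are an integer $L$ and a finite family of pairs $(f,K)$, where $K\subset\partial G$ is compact and $f\in\mathcal{A}$ satisfies $0\leq f\leq1$ and vanishes near $K$, with the following property. For each $\gamma\in G$ with $|\gamma|\geq L$, some pair $(f_\gamma,K_\gamma)$ of the family satisfies the following conditions.

\textup{(a)} We have $\gamma^{-1}\zeta\in K_\gamma$ whenever $\zeta\in\partial G$ and $(\gamma|\zeta)\geq|\gamma|-\delta$.

\textup{(b)} We have $f_\gamma(\gamma^{-1}x)=1$ whenever $x\in G$ and $(\gamma|x)\leq|\gamma|-L$.
\end{lemm}
\begin{proof}
Take $L>5\delta$. For $b\in G$ with $|b|=L$, let $K$ and $Y$ be the closures of $\{\zeta\in\partial G:(b|\zeta)\leq3\delta\}$ and $\{z\in G:(b|z)\geq L-\delta\}$, respectively. They are disjoint by \eqref{hyp}, so Lemma \ref{ury} gives a function $f$. This defines the family.

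Given $\gamma$, take the pair attached to the point $b$ of length $L$ on a geodesic from $e$ to $\gamma^{-1}$. Thus $(b|\gamma^{-1})=L$. In (a), we have $(\gamma^{-1}|\gamma^{-1}\zeta)\leq2\delta$, and hence $(b|\gamma^{-1}\zeta)\leq3\delta$. In (b), we have $(\gamma^{-1}|\gamma^{-1}x)\geq L$, and hence $(b|\gamma^{-1}x)\geq L-\delta$.
\end{proof}

\begin{lemm}\label{small}
Let $O\subset\Gb$ be an open set meeting $\partial G$, and let $\epsilon>0$.

\textup{(1)} For $\xi\in O\cap\partial G$, there is a continuous function $\varphi\colon\Gb\to[0,1]$ supported in $O$ such that $\varphi=1$ near $\xi$ and $[M_\varphi]<\epsilon$.

\textup{(2)} There is an isometry $J$ on $\ell^2(G)$ with range in $\ell^2(O\cap G)$ and $[J]<\epsilon$.
\end{lemm}
\begin{proof}
(1) Let $\gamma_n$ be the point of length $n$ on a geodesic ray from $e$ to $\xi$, and set $\varphi_n:=1-f_{\gamma_n}(\gamma_n^{-1}\,\cdot\,)$. By (a), $\varphi_n=1$ near $\xi$. By (b), the supports of $\varphi_n$ shrink to $\xi$. The defects $[M_{\varphi_n}]=[M_{f_{\gamma_n}}]$ are bounded, and the entries of $\partial_sM_{\varphi_n}$ tend to $0$. By (S3), a convex combination of the $\varphi_n$ with large $n$ will do.

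(2) Take $g$ of infinite order whose attracting and repelling points $g^+,g^-$ lie in $O$. Take $\varphi$ as in (1) for $\xi=g^+$, with $g^-$ outside its support. Fix Lipschitz functions $f_1,f_2$ on $[0,1]$ with $f_1^2+f_2^2=1$ and $f_1(0)=f_2(1)=0$. For large $n$, the sets $g^n\operatorname{supp}(f_1\circ\varphi)$ and $g^{-n}\operatorname{supp}(f_2\circ\varphi)$ are disjoint subsets of $O$. Then
\[ J:=\lambda(g^n)M_{f_1\circ\varphi}+\lambda(g^{-n})M_{f_2\circ\varphi} \]
is an isometry with range in $\ell^2(O\cap G)$. Its defect is at most $(\mathrm{Lip}f_1+\mathrm{Lip}f_2)[M_\varphi]$, which can be made less than $\epsilon$.
\end{proof}

\subsection{The Damping Technique}
For $w\in H_\pi$, the map $\delta_x\mapsto\pi(x)^{-1}w$ is an exact intertwiner on the finitely supported vectors. In general it is not even closable. We will show that it is nevertheless a limit of bounded operators of small defect.

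Let $V$ be a linear map from the finitely supported vectors of $\ell^2(G)$ to $H_\pi$ such that each $\partial_sV$ extends to an element of $\mathcal{S}_p$. We say that $V$ is \textit{approximable} if there are bounded operators $V_n$ with $V_n\delta_x\to V\delta_x$ for all $x$ and $[V_n-V]\to0$. The approximable maps form a vector space. This space is closed under the same kind of convergence and is invariant under $V\mapsto V\lambda(\gamma)$.

In the next proof we divide by an operator with positive real part. This is suggested by the normalized Cauchy transform in Clark's theory of rank one perturbations \cite{Cl}.

\begin{lemm}\label{damp}
Let $(\sigma,P)$ be a boundary representation. Let $f\in\mathcal{A}$ vanish near a compact set $K\subset\partial G$, and let $u\in P(K)H_\sigma$. Then the map
\[ V=V_{f,u}\colon\delta_x\mapsto f(x)\sigma(x)^{-1}u \]
is approximable. Moreover, $[V]\leq C\|u\|$ for a constant $C$ depending only on $f$ and $K$.
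\end{lemm}
\begin{proof}
We may assume that $\|u\|=1$. All constants below depend only on $f$ and $K$.

\textit{Step 1.} Let $X$ be the set of $x\in G$ such that $f$ does not vanish identically on $\{x\}\cup xS$. Set $A\delta_x:=\sigma(x)^{-1}u$ for $x\in X$, and $A\delta_x:=0$ otherwise. Thus $V=AM_f$. The closure of $X$ misses $K$, so $(x|\zeta)$ is bounded for $x\in X$ and $\zeta\in K$. By \eqref{hyp}, there is $D$ such that $(x^{-1}|\zeta')\geq|x|-D$ for all $x\in X$ and $\zeta'\in x^{-1}K$.

The vector $A\delta_x$ lies in $P(x^{-1}K)H_\sigma$. If $\langle A\delta_y,A\delta_x\rangle\neq0$, then $x^{-1}K$ meets $y^{-1}K$, and so $(x^{-1}|y^{-1})\geq\min\{|x|,|y|\}-D-\delta$. Hence there is an integer $r$ such that
\begin{equation}\label{orth}
\langle A\delta_y,A\delta_x\rangle\neq0\quad\Longrightarrow\quad|xy^{-1}|\leq\bigl||x|-|y|\bigr|+r .
\end{equation}
In particular, by the Schur test, the restrictions $A_m$ of $A$ to the spheres $\{|x|=m\}$ are uniformly bounded.

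\textit{Step 2.} We split the Gram matrix of $A$ into two halves. Set $\theta(x,y):=1/2$ if $|xy^{-1}|\leq r+2$. Otherwise, set $\theta(x,y):=1$, $1/2$ or $0$ according as $|x|<|y|$, $|x|=|y|$ or $|x|>|y|$. Define a matrix $\Theta$ by
\[ \Theta(x,y):=\theta(x,y)\langle A\delta_y,A\delta_x\rangle . \]
Then $\Theta+\Theta^*=A^*A$ as matrices. Moreover,
\begin{equation}\label{inv}
\Theta(xs,ys)=\Theta(x,y)\qquad\text{if } s\in S \text{ and } x,y,xs,ys\in X .
\end{equation}
Indeed, the inner product and $|xy^{-1}|$ are unchanged. If the inner product is nonzero and $|xy^{-1}|>r+2$, then $||x|-|y||>2$ by \eqref{orth}, so the sign of $|x|-|y|$ is also unchanged.

Let $\Theta_{mn}$ be the block of $\Theta$ with $|x|=m$ and $|y|=n$. It is $0$ if $m>n+r+2$, and it is $A_m^*A_n$ if $n>m+r+2$. In the remaining cases it has boundedly many nonzero entries in each row and each column, by \eqref{orth}. Hence $\sup_{m,n}\|\Theta_{mn}\|<\infty$.

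Fix $s\in S$ and set $h:=\nabla_sf$. Write $h_n$ for the restriction of $h$ to the sphere of radius $n$. Since $f\in\mathcal{A}$, we have
\[ \|AM_h\|_p\leq C\sum_n\|h_n\|_{\ell^p}<\infty,\qquad\|\Theta M_h\|_p\leq C\sum_n(n+r+3)\|h_n\|_{\ell^p}<\infty . \]
We also have $\sigma(s)V=AM_{f+h}\rho(s)$. Thus $\partial_sV=AM_h\rho(s)$, which proves the bound on $[V]$.

\textit{Step 3.} Let $\mathcal{D}$ be the Banach space of vectors $a\in\ell^2(G)$ with $\sum_m2^m\|a_m\|<\infty$, where $a_m$ is the restriction of $a$ to the sphere of radius $m$. The finitely supported vectors are dense in $\mathcal{D}$. By the block estimates, $A\colon\mathcal{D}\to H_\sigma$ is bounded, and $\Theta$, $M_f$ and $\rho(s)$ are bounded on $\mathcal{D}$.

Set $F:=M_f\Theta M_f$. Then $\mathrm{Re}\langle Fb,b\rangle=\frac12\|Vb\|^2$ for $b\in\mathcal{D}$. For small $t>0$, define operators on $\mathcal{D}$ by
\[ B_t:=(1+tF)^{-1},\qquad V_t:=VB_t . \]
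For $a\in\mathcal{D}$ and $b=B_ta$, we have
\[ \|b\|^2+\tfrac t2\|V_ta\|^2=\mathrm{Re}\langle a,b\rangle\leq\|a\|\,\|b\| . \]
Hence $\|b\|\leq\|a\|$ and $t\|V_ta\|^2\leq\frac12\|a\|^2$. So $B_t$ and $\sqrt t\,V_t$ extend to contractions on $\ell^2(G)$.

As $t\to0$, we have $B_ta\to a$ in $\mathcal{D}$ for $a\in\mathcal{D}$. Therefore $V_t\delta_x\to V\delta_x$ for all $x$, and $\sqrt t\,V_t\to0$ and $B_t\to1$ strongly on $\ell^2(G)$. Since the $B_t$ are contractions, we also have $B_t^*\to1$ strongly.

\textit{Step 4.} By \eqref{inv}, $\rho(s)F\rho(s)^{-1}=M_{f+h}\Theta M_{f+h}$. Hence
\[ \partial_sF=(M_h\Theta M_{f+h}+M_f\Theta M_h)\rho(s). \]
On $\mathcal{D}$ we have $M_h\Theta=(AM_h)^*A-(\Theta M_h)^*$. It follows that
\[ \partial_sF=Z+(AM_h)^*\sigma(s)V,\qquad Z:=\bigl(M_f\Theta M_h-(\Theta M_h)^*M_{f+h}\bigr)\rho(s)\in\mathcal{S}_p . \]
Using $\partial_sB_t=-tB_t(\partial_sF)B_t$, we obtain
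\[ \partial_sV_t-\partial_sV=(\partial_sV)(B_t-1)-tV_tZB_t-(\sqrt t\,V_t)(AM_h)^*\sigma(s)(\sqrt t\,V_t). \]
The second term has $p$-norm at most $\sqrt t\,\|Z\|_p$. The first and the third tend to $0$ in $\mathcal{S}_p$ by (S1). Thus $[V_t-V]\to0$.
\end{proof}

\begin{prop}\label{key}
Let $\pi$ be tempered and let $w\in H_\pi$. Then there are bounded operators $V_n\colon\ell^2(G)\to H_\pi$ such that $[V_n]\to0$ and $V_n\delta_x\to\pi(x)^{-1}w$ for all $x\in G$.
\end{prop}
\begin{proof}
By composing with the projection onto $H_\pi$, we may assume that $\pi$ is a boundary representation, with measure $P$. Let $n>L$. Choose a Borel partition $\{B_\gamma\}_{|\gamma|=n}$ of $\partial G$ such that $(\gamma|\zeta)\geq n-\delta$ for $\zeta\in B_\gamma$. Set $w_\gamma:=P(B_\gamma)w$. By Lemma \ref{scale} (a), the vector $u_\gamma:=\pi(\gamma)^{-1}w_\gamma$ lies in $P(K_\gamma)H_\pi$. By Lemma \ref{damp}, the map
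\[ V^\gamma:=V_{f_\gamma,u_\gamma}\lambda(\gamma)^{-1}\colon\delta_x\mapsto f_\gamma(\gamma^{-1}x)\,\pi(x)^{-1}w_\gamma \]
is approximable, and $[V^\gamma]\leq C\|w_\gamma\|$. The constant $C$ is independent of $\gamma$ and $n$, because the family of pairs is finite.

Set $V^{(n)}:=\sum_{|\gamma|=n}V^\gamma$. By Lemma \ref{scale} (b), we have $V^{(n)}\delta_x=\pi(x)^{-1}w$ for $|x|\leq n-L$. For the same reason, $(\partial_sV^\gamma)\delta_x=0$ unless $x$ lies in
\[ E_\gamma:=\{x\in G:(\gamma|x)>n-L-1\}. \]
By \eqref{count}, each $x$ lies in at most $N$ of these sets, with $N$ independent of $n$. So $\partial_sV^{(n)}$ is the product of the row $(\partial_sV^\gamma)_\gamma$ and the column $(M_{1_{E_\gamma}})_\gamma$, and the column has norm at most $\sqrt N$. By (S2),
\[ [V^{(n)}]^2\leq NC^2\sum_\gamma\|w_\gamma\|^2=NC^2\|w\|^2 . \]
The entries of $\partial_sV^{(n)}$ tend to $0$. By (S3), there is a convex combination of the $V^{(m)}$, $m\geq n$, with defect less than $1/n$. These combinations are approximable, and hence so is their limit $\delta_x\mapsto\pi(x)^{-1}w$. As the limit has defect $0$, this is the assertion.
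\end{proof}

\subsection{Embeddings of Small Defect}
We construct isometries by the following device.

\begin{lemm}\label{cascade}
Let $W_j\colon H_\pi\to H_{\sigma_j}$ and $C_j\colon H_\pi\to H_\pi$ satisfy $W_j^*W_j+C_j^*C_j=1$ for $j\geq1$. Suppose that $C_j\cdots C_1\to0$ strongly. Set $X_j:=W_jC_{j-1}\cdots C_1$. Then the column $(X_j)_j\colon H_\pi\to\bigoplus_jH_{\sigma_j}$ is an isometry with defect at most $\sum_j([W_j]+[C_j])$.
\end{lemm}
\begin{proof}
The column $(X_1,\dots,X_n,C_n\cdots C_1)$ is obtained from the previous one by applying the isometric column $(W_n,C_n)$ to the last entry. So it is an isometry with defect at most $\sum_{j\leq n}([W_j]+[C_j])$. Drop the last entry and let $n\to\infty$, using (S1).
\end{proof}

\begin{prop}\label{into}
For a tempered representation $\pi$ and $\epsilon>0$, there is an isometry $H_\pi\to H_{\rho^\infty}$ with defect less than $\epsilon$.
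\end{prop}
\begin{proof}
By Zorn's lemma, $\pi$ is the sum of a subrepresentation of $\rho^\infty$ and a representation with no nonzero subrepresentation contained in $\rho$. So we may assume that $\pi$ is of the second kind. Then, for $b,w\in H_\pi$,
\begin{equation}\label{sing}
\sum_x|\langle b,\pi(x)^{-1}w\rangle|^2<\infty\quad\Longrightarrow\quad\langle b,w\rangle=0 .
\end{equation}
Indeed, $b\mapsto(\langle b,\pi(x)^{-1}w\rangle)_x$ is a closed intertwiner from its natural domain to $\ell^2(G)$. Its polar part is a bounded intertwiner, so it vanishes.

Let $w_1,\dots,w_k\in H_\pi$. Apply Proposition \ref{key} to each $w_i$, and let $V_n\colon\ell^2(G)^k\to H_\pi$ be the row formed by the resulting operators. Set
\[ C^{(n)}:=(1+V_nV_n^*)^{-1/2},\qquad W^{(n)}:=V_n^*C^{(n)} . \]
Then $W^{(n)*}W^{(n)}+(C^{(n)})^2=1$. These two operators are corners of the functions $(1+t^2)^{-1/2}$ and $t(1+t^2)^{-1/2}$ of $\bigl(\begin{smallmatrix}0&V_n^*\\V_n&0\end{smallmatrix}\bigr)$. By (S4), their defects tend to $0$.

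We claim that $C^{(n)}w_i\to0$. Set $b_n:=(1+V_nV_n^*)^{-1}w_i$. Then
\[ \|b_n\|^2+\|V_n^*b_n\|^2=\langle b_n,w_i\rangle=\|C^{(n)}w_i\|^2\leq\|w_i\|^2 . \]
Let $b$ be the weak limit of a subsequence of $b_n$. Along this subsequence, the $x$-coordinate of the $i$-th component of $V_n^*b_n$ tends to $\langle b,\pi(x)^{-1}w_i\rangle$. By Fatou's lemma and \eqref{sing}, we get $\langle b,w_i\rangle=0$. Hence $\langle b_n,w_i\rangle\to0$, which proves the claim.

Take a dense sequence $\{a_i\}$ in $H_\pi$. By the claim, we can choose $W_j$ and $C_j$ inductively, each $W_j$ mapping into a finite multiple of $\ell^2(G)$, so that $[W_j]+[C_j]<2^{-j}\epsilon$ and $\|C_j\cdots C_1a_i\|<1/j$ for $i\leq j$. Now apply Lemma \ref{cascade}.
\end{proof}

\begin{prop}\label{from}
For a nonzero tempered representation $\pi$ and $\epsilon>0$, there is an isometry $H_{\rho^\infty}\to H_\pi$ with defect less than $\epsilon$.
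\end{prop}
\begin{proof}
\textit{Step 1.} By Proposition \ref{key}, there is a bounded operator $V\colon\ell^2(G)\to H_\pi$ with $\|V\delta_e\|>\kappa[V]$, where $\kappa$ is as in Lemma \ref{walk}. Set $T:=V^*V$ and $\omega(x):=\rho(x)T\delta_x$. Thus
\[ T\delta_x=\sum_{k\in G}\omega(x)(k)\,\delta_{kx},\qquad\omega(x)(e)=\|V\delta_x\|^2 . \]
We will compress $T$ to an invertible operator by an isometry of finite defect.

Apply Lemma \ref{walk} to $V$ and to $T$. With positive probability, $\lim_n\|V\delta_{Z_n}\|>0$. So there is a sequence $z_n\in G$ converging to a point $\xi\in\partial G$ with trivial stabilizer, such that $\omega(z_n)$ converges in $\ell^2(G)$ to a vector $\omega_\infty$ with $c:=\omega_\infty(e)>0$. Since $\nabla_s\omega$ vanishes at infinity, we also have $\omega(z_ny)\to\omega_\infty$ for every $y\in G$. For every $\varphi\in C(\Gb)$, it follows that
\[ \lim_n\|M_\varphi(T-c)\lambda(z_n)\delta_y\|^2=\sum_{k\neq e}|\omega_\infty(k)|^2\,|\varphi(k\xi)|^2 . \]
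Note that $k\xi\neq\xi$ for $k\neq e$. Hence, for each $a\in\ell^2(G)$,
\begin{equation}\label{local}
\limsup_n\|M_\varphi(T-c)\lambda(z_n)a\|\to0\quad\text{as $\operatorname{supp}\varphi$ shrinks to $\xi$, with $0\leq\varphi\leq1$.}
\end{equation}

\textit{Step 2.} Passing to a subsequence, we may assume that $z_n^{-1}\to\eta$ and $z_n^{-1}\xi\to\eta'$. Choose an open set $O\subset\Gb$ meeting $\partial G$ whose closure contains neither $\eta$ nor $\eta'$. Then the compact sets $z_n\overline O$ converge to $\xi$, and they do not contain $\xi$ for large $n$.

For each $m$, we make three successive choices. First, by Lemma \ref{small} (2), we take an isometry $J_m$ with range in $\ell^2(O\cap G)$ and $[J_m]<1/m$. Next, by Lemma \ref{small} (1), we take $\varphi_m$ with very small support around $\xi$, equal to $1$ near $\xi$, and with $[M_{\varphi_m}]<1/m$. Finally, we take $n(m)$ very large. Set
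\[ \Omega_m:=z_{n(m)}\overline O,\qquad R_m:=\lambda(z_{n(m)})J_m,\qquad Y_m:=M_{\varphi_m}(T-c)R_m . \]
By \eqref{local}, the choices can be made so that the following conditions hold.

(i) The sets $\operatorname{supp}\varphi_m$ shrink to $\xi$, we have $\xi\notin\Omega_m$, and $\varphi_m=1$ on $\Omega_m$.

(ii) We have $\|Y_m\delta_y\|<1/m$ for $|y|\leq m$. In particular, $Y_m\to0$ strongly.

The range of $R_m$ lies in $\ell^2(\Omega_m\cap G)$, and $[R_m]<1/m$. By (S1),
\[ [Y_m]\leq\frac2m\|T-c\|+\max_{s\in S}\|M_{\varphi_m}\partial_sT\|_p\longrightarrow0 . \]

\textit{Step 3.} Set $\epsilon_j:=2^{-j-2}c$ for $j\geq1$. Fix Lipschitz functions $\beta_j,\chi_j\colon\mathbf{R}\to[0,1]$ with $\beta_j^2+\chi_j^2=1$, $\chi_j(0)=0$, and $\beta_j(t)=0$ for $t\geq\epsilon_j^2$. For fixed $j$ and $m\to\infty$, the operators $\chi_j(Y_m^*Y_m)$ tend to $0$ strongly. By (S4), their defects and those of $\beta_j(Y_m^*Y_m)$ tend to $0$. Hence we can select a subsequence inductively, and relabel it by $j$, so that the operators
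\[ W_j:=\beta_j(Y_j^*Y_j),\qquad C_j:=\chi_j(Y_j^*Y_j) \]
satisfy $[W_j]+[C_j]+[R_j]<2^{-j}$ and $C_j\cdots C_1\to0$ strongly. By (i), we can also arrange that $\Omega_i\cap\Omega_j=\emptyset$ and $\varphi_j=1$ on $\Omega_i$ whenever $i>j$. Note that $\|Y_jW_j\|\leq\epsilon_j$.

The row $R:=(R_1,R_2,\dots)\colon H_{\rho^\infty}\to\ell^2(G)$ is an isometry of finite defect. With $X_j$ as in Lemma \ref{cascade}, so is $X:=\sum_jR_jX_j$. Let $a\in\ell^2(G)$ be a unit vector. Set $b_j:=\sum_{i\geq j}R_iX_ia$ and $q(b):=\langle(T-c)b,b\rangle$. Both $b_j$ and $b_{j+1}$ are fixed by $M_{\varphi_j}$, so
\[ q(b_j)-q(b_{j+1})=\langle Y_jX_ja,b_j\rangle+\langle b_{j+1},Y_jX_ja\rangle . \]
The right side has modulus at most $2\epsilon_j$. Summing over $j$ gives $|q(Xa)|\leq c/2$, and hence $X^*TX\geq c/2$. By (S4),
\[ I:=VX(X^*TX)^{-1/2}R\colon H_{\rho^\infty}\to H_\pi \]
is an isometry of finite defect.

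Finally, let $\Sigma$ be the unilateral shift of the summands of $\rho^\infty$. It commutes with $\rho^\infty$, and $\Sigma^{*n}\to0$ strongly. By (S1), $[I\Sigma^n]\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wvn}]
We finish as in the proof of Voiculescu's theorem \cite{V}. By Proposition \ref{into} for $\sigma^\infty$ and Proposition \ref{from} for $\pi$, there is an isometry $I\colon H_{\sigma^\infty}\to H_\pi$ with $[I]<\epsilon/10$. Let $\Sigma$ be the unilateral shift of the summands of $\sigma^\infty$, and let $\iota$ be the inclusion of the first summand. Then
\[ U_1(a\oplus b):=(1-II^*)a+I\Sigma I^*a+I\iota b \]
is a surjective isometry $H_\pi\oplus H_\sigma\to H_\pi$, and $[U_1]\leq5[I]<\epsilon/2$. By symmetry, there is a surjective isometry $U_2\colon H_\pi\oplus H_\sigma\to H_\sigma$ with $[U_2]<\epsilon/2$. Take $U:=U_2U_1^*$.
\end{proof}

\subsection{Cocycle Conjugacy}
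We now return to actions. Scalars are real and $p=2$.

\begin{proof}[Proof of Theorem \ref{main} \textup{(1)}]
Let $\pi$ and $\sigma$ be nonzero and tempered. Since $G$ is hyperbolic, the kernel of the map from the free group $\mathbf{F}(S)$ onto $G$ is normally generated by finitely many words. Let $l\geq1$ bound their lengths, and let $0<\epsilon<1/l$. Take $U$ as in Theorem \ref{wvn}. Applying Lemma \ref{spin} to $U^*\sigma(s)U\pi(s)^{-1}$, we get real unitaries $u_s\in R(H_\pi)$ with
\[ \Ad u_s\circ\alpha^\pi_s=\alpha_U^{-1}\circ\alpha^\sigma_s\circ\alpha_U,\qquad\|u_s-1\|_\tau<\epsilon . \]
Extend $u$ to a cocycle of $\mathbf{F}(S)$ for the action $\alpha^\pi$. The displayed equality then holds for every word.

For a relator $w$, it says that $\Ad u_w=\mathrm{id}$. So $u_w$ is a real scalar unitary, that is, $u_w=\pm1$. On the other hand, $\|u_w-1\|_\tau\leq l\epsilon<1$. Hence $u_w=1$, and $u$ descends to a cocycle of $G$.
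\end{proof}

For the second part we use a weight from Ozawa's work on wreath products \cite{Oz}.

\begin{proof}[Proof of Theorem \ref{main} \textup{(2)}]
By (1), it remains to show that outer conjugacy implies temperedness. We may identify the two factors with $M:=R(\ell^2(G))$ so that $\alpha^{\pi^\infty}_g=\Ad u_g\circ\alpha^\rho_g$. Fix a unit vector $w\in H_\pi$, and set $\phi(g):=\langle\pi(g)w,w\rangle$. The copies of $w$ in the summands of $\pi^\infty$ give unitaries $y_n\in M$ which are orthonormal in $L^2(M)$ and satisfy $\langle\alpha^{\pi^\infty}_g(y_n),y_n\rangle=\phi(g)$.

The ordered products $c_A:=\prod_{x\in A}c(\delta_x)$, for finite sets $A\subset G$, form an orthonormal basis of $L^2(M)$. Set $m_A(x):=(|x|+\#A)1_A(x)$ and $\mu_A:=m_A/\|m_A\|_1$, with $\mu_\emptyset:=\delta_e$. For $g,x\in G$, we have
\[ \|m_{Ag^{-1}}-\rho(g)m_A\|_1\leq|g|\,\#A,\qquad\|m_{A\triangle\{x\}}-m_A\|_1\leq2\#A+|x|+1 . \]
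Moreover, $\#A/\|m_A\|_1\to0$ as $A$ leaves every finite family of sets. Define an isometry $T\colon L^2(M)\to L^2(M)\otimes\ell^2(G)$ by $Tc_A:=c_A\otimes\mu_A^{1/2}$. We have $\alpha_g^\rho(c_A)=\pm c_{Ag^{-1}}$, and left or right multiplication by $c(\delta_x)$ sends $c_A$ to $\pm c_{A\triangle\{x\}}$. Therefore, for any polynomial $a$ in the $c(\delta_x)$, the operator $W\colon y\mapsto a\,\alpha_g^\rho(y)\,a^*$ on $L^2(M)$ has the property that $TW-(W\otimes\rho(g))T$ is compact.

By Kaplansky's theorem, we can take $a$ with $\|a\|\leq1$ and $\|a-u_g\|_\tau<\epsilon$. Then $W$ is a contraction, and $|\langle Wy_n,y_n\rangle-\phi(g)|\leq2\epsilon$. Regard $Ty_n$ as a function on $G$, and set $b_n(x):=\|(Ty_n)(x)\|$. These are unit vectors of $\ell^2(G)$. Since $y_n\to0$ weakly, we have
\[ |\langle Wy_n,y_n\rangle|\leq\langle\rho(g)b_n,b_n\rangle+o(1). \]
As $\epsilon$ is arbitrary, we get $|\phi(g)|\leq\liminf_n\langle\rho(g)b_n,b_n\rangle$ for every $g$.

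Let $f$ be a complex function supported in the ball of radius $r$. By the rapid decay property of hyperbolic groups \cite{dH}, there are constants $C$ and $k$, depending only on $(G,S)$, such that
\[ \Bigl|\sum_gf(g)\phi(g)\Bigr|\leq\|\rho(|f|)\|\leq C(1+r)^k\|f\|_{\ell^2}\leq C(1+r)^k\|\rho(f)\| . \]
Apply this to the convolution powers of $f^**f$ and take roots. We see that the spectral measure of $\pi(f)^*\pi(f)$ at $w$ is supported in $[0,\|\rho(f)\|^2]$. The real vectors $w$ span the complexification of $H_\pi$, so $\|\pi(f)\|\leq\|\rho(f)\|$. Thus $\pi$ is tempered.
\end{proof}

\section{Examples}
\label{ex}
We begin with groups to which Theorem \ref{main} applies. Non-abelian free groups of finite rank and $\mathrm{PSL}_2(\mathbf{Z})$ have $Q(G)=0$. Cocompact lattices in $\mathrm{PSL}_2(\mathbf{R})$, which include the fundamental groups of closed orientable surfaces of genus at least $2$, have $Q(G)=1$. A torsion-free non-elementary convex cocompact subgroup of $\mathrm{PSL}_2(\mathbf{C})$ which is not a lattice has $Q(G)<2$, since its limit set is Ahlfors regular of dimension less than $2$ \cite{Su}.

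\begin{exam}
Let $G$ be a cocompact lattice in $\mathrm{PSL}_2(\mathbf{R})$. Consider the multiples of $\rho$, the representations $\ell^2(G/A)$ for amenable subgroups $A$, and the restrictions to $G$ of the principal and discrete series, regarded as real representations. All their Bogoliubov actions are cocycle conjugate, so all the crossed products are isomorphic. The actions are not all conjugate.
\end{exam}
\begin{proof}
These representations are tempered. The action $\alpha^\rho$ is mixing. If $A$ is infinite, then the action associated with $\ell^2(G/A)$ is not mixing, because $A$ fixes $c(\delta_A)$.
\end{proof}

\begin{exam}
Let $G$ be as in Theorem \ref{main}, and let $\beta$ be the Bernoulli shift on $\bigotimes_G(M_2(\mathbf{C}),\mathrm{tr})$. Then every tempered Bogoliubov action $\alpha$ is cocycle conjugate to $\alpha\otimes\beta$.
\end{exam}
\begin{proof}
Let $c^1_x,c^2_x,c^3_x$, for $x\in G$, be the canonical generators for $\rho^{\oplus3}$. The elements $c_x^1c_x^2$ and $c_x^2c_x^3$ generate a copy of $M_2(\mathbf{C})$, and these copies commute with each other. The self-adjoint unitaries $ic_x^1c_x^2c_x^3$ anticommute with each other and commute with all these copies. Together they generate the factor. Hence $\alpha^{\rho^{\oplus3}}$ is conjugate to $\alpha^\rho\otimes\beta$, and we apply Theorem \ref{main}.
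\end{proof}

Theorem \ref{wvn} also gives uniqueness on factors of type $\mathrm{III}$.

\begin{exam}
Let $0<\mu<1/2$. A nonzero tempered unitary representation $\pi$ of $\mathbf{F}_n$, $2\leq n<\infty$, acts on the weak closure of the CAR algebra of $H_\pi$ in the gauge invariant quasi-free state with symbol $\mu1$. This closure is the Powers factor of type $\mathrm{III}_{\mu/(1-\mu)}$. For fixed $\mu$ and $n$, all these actions are cocycle conjugate.
\end{exam}
\begin{proof}
Let $T$ be a unitary with $T-1\in\mathcal{S}_2$. It has an eigenbasis with eigenvalues $e^{it_j}$, where $\sum_jt_j^2<\infty$. The corresponding number operators $n_j$ are independent projections with mean $\mu$. So $\prod_j\exp(it_j(n_j-\mu))$ converges strongly to a unitary which implements the quasi-free automorphism given by $T$. Apply this to the operators $U^*\sigma(s)U\pi(s)^{-1}$ from Theorem \ref{wvn}, where $s$ runs over the free generators. Any choice of unitaries on the free generators extends to a cocycle.
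\end{proof}

Some restriction on $p$ is needed in Theorem \ref{wvn}. Suppose that $G$ has property (T) and that $U$ is a unitary with $\partial_sU\in\mathcal{S}_2$ for all $s\in S$. Then the cocycle $g\mapsto\sigma(g)U\pi(g)^{-1}-U$ is a coboundary in $\mathcal{S}_2$. So a Hilbert--Schmidt perturbation of $U$ is an exact intertwiner. Its kernel and cokernel are finite dimensional tempered representations, hence zero, and $\pi$ is equivalent to $\sigma$. Thus the conclusion of Theorem \ref{wvn} fails for such groups when $p=2$.

We leave two questions open. The first is whether Theorem \ref{main} (1) holds for some hyperbolic group with $Q(G)\geq2$. The second is whether $\alpha^\rho$ is cocycle conjugate to the Bernoulli shift $\beta$ itself.

\end{document}
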